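# Weak randomness and Shelah's cube lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G(r)$ be the least $N$ such that every $r$-coloring of the edges of the grid $K_N\,\square\,K_N$ contains a rectangle whose opposite edges have equal colors. The two-dimensional case of Shelah's cube lemma gives $G(r)\le r^{\binom{r+1}{2}}+1$, and the later upper bounds known to us are all asymptotically equal to this one. We show that it is not sharp even in the exponent, by proving $G(r)\le r^{(13/28+o(1))r^2}$. We also give a short proof of an improvement by a factor of $2^{(1/2-o(1))r^2}$. The short proof uses a quantitative version of persistence under substitution, and the main proof uses a decomposition into weakly random pieces.

## 1. Introduction

The pigeonhole principle implies that every $r$-coloring of the edges of a large enough grid $K_N\,\square\,K_N$ contains an *alternating rectangle*, that is, one whose opposite edges have equal colors. Indeed, fix $r+1$ rows. If there are more than $r^{\binom{r+1}{2}}$ columns, then two columns are colored identically on these rows, and two of the $r+1$ edges joining these columns have the same color. Hence the least such $N$, the *grid Ramsey number* $G(r)$, satisfies

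$$G(r)\le r^{\binom{r+1}{2}}+1. \tag{1.1}$$

This is the basic case of the cube lemma in Shelah's proof of the Hales–Jewett Theorem [She88]. It is natural to ask how much this argument loses.

Graham, Rothschild and Spencer [GRS90] asked whether $G(r)$ is polynomial. Conlon, Fox, Lee and Sudakov [CFLS15] showed that it is not, by proving $G(r)>2^{c(\log r)^{5/2}/\sqrt{\log\log r}}$. The upper bound has hardly moved. Gyárfás [Gya94] and Corsten [Cor17] improved (1.1) by lower order terms, and Milićević [Mil20] improved it by a factor of $1-\Omega(r^{-2})$. To our knowledge, it has remained open even whether $G(r)=o\big(r^{\binom{r+1}{2}}\big)$. One reason is given by [CFLS15, Theorem 1.3(iii)]: a grid with $cr^2$ rows and $r^{r^2/2}/e^{r^2}$ columns can avoid alternating rectangles, so no argument confined to $cr^2$ rows can improve the exponent.

In this paper we show that (1.1) is sharp neither asymptotically nor in the exponent. Our first result (Theorem 3.1) replaces the base $r$ by $(1/2+o(1))r$. Our main result (Theorem 5.1) is that, for all sufficiently large $r$,

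$$G(r)\le\big(2\,r^{13/28}\ln r\big)^{r^2}.$$

We do not determine the order of magnitude of $\log G(r)$.

The proof of Theorem 3.1 uses an idea from the work of Coregliano and Malliaris [CM22] on weakly random graphons. They show that the graphs that persist in all subgraphons of a graphon are closed under substitution [CM22, Lemma 4.6]. The reason is that, once all but one of the vertices of a copy are fixed, the candidates for the last vertex form a subgraphon. They also obtain weakly random subgraphons by passing to sub-objects until nothing more changes [CM22, Lemma 5.6].

We apply the substitution idea to the graph of pairs of rows on which two random columns agree. Complete bipartite graphs turn out to have more than their expected density in this graph. A gain of a factor of $2$ per edge persists in all sets of candidates, so substitution transfers it to cliques. By splitting the columns into weakly random pieces, through an iteration that resembles theirs, we then obtain a gain of $r^{1/7-o(1)}$ per edge on half of the edges of a clique.

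The main analytic ingredients, positivity of odd moments and sifting, come from Kelley and Meka [KM23], in the form developed for matrices by Kelley, Lovett and Meka [KLM24]. We prove the versions that we need. Apart from textbook facts, the only result used without proof is Finner's inequality.

The paper is organized as follows. Section 2 sets the notation. Section 3 treats persistence and proves Theorem 3.1. Section 4, which does not depend on Section 3, develops weak randomness for codes. Section 5 applies it to grids, and Section 6 discusses open problems.

## 2. Preliminaries

We write $[n]=\{1,\dots,n\}$. Random elements of finite sets are uniform and independent unless stated otherwise. We always assume $r\ge2$.

### 2.1. Densities and substitution

For a graph $F$ and a symmetric function $\Gamma\colon X\times X\to\{0,1\}$, let

$$t(F,\Gamma)=\mathbb E_{x\in X^{V(F)}}\prod_{\{v,v'\}\in E(F)}\Gamma(x_v,x_{v'}).$$

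We write $e(F)$ for the number of edges of $F$ and $\overline K_k$ for the empty graph on $k$ vertices. The *substitution* $H^{v\to F}$ is obtained from $H$ by replacing $v$ with a copy of $F$ and joining each vertex of this copy to each neighbor of $v$.

We will use the following case of Finner's inequality [Fin92]. If $f_1,\dots,f_m$ are non-negative functions of a family of independent random variables, and each variable occurs in at most $n$ of these functions, then

$$\mathbb E\prod_i f_i\le\prod_i\big(\mathbb E f_i^{\,n}\big)^{1/n}. \tag{2.1}$$

### 2.2. Agreement graphs

Except in Section 4, we fix an $r$-coloring without alternating rectangles of a grid with row set $A$ and column set $B$, where $|A|=|B|=N$. Let $\chi(a,a';b)$ be the color of the edge between $(a,b)$ and $(a',b)$. Let $\chi(a;b,b')$ be the color of the edge between $(a,b)$ and $(a,b')$. By convention, $\chi(a,a;b)=1$.

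Following [CFLS15], the *agreement graph* of $b,b'\in B$ is given by

$$\Gamma_{b,b'}(a,a')=\mathbb 1\big[\chi(a,a';b)=\chi(a,a';b')\big].$$

It has a loop at each vertex. The absence of alternating rectangles says exactly that, for $b\ne b'$, the map $\chi(\,\cdot\,;b,b')$ is a proper $r$-coloring of $\Gamma_{b,b'}$ with its loops removed.

For non-empty $X\subseteq A$, let

$$Z_X(F)=\mathbb E_{b,b'\in B}\;t\big(F,\Gamma_{b,b'}|_{X\times X}\big).$$

**Lemma 2.1.** *The following hold for every non-empty $X\subseteq A$.*

1. *If $F'$ is obtained from $F$ by adding an edge, then $Z_X(F')\ge Z_X(F)/r$.*
2. *If $k\ge r+1$, then $Z_X(K_k)\le 1/N+\binom k2/|X|$.*
3. *If $F$ is bipartite with maximum degree at most $n$ and $e(F)\le n^2$, then $Z_X(F)\le Z_X(K_{n,n})^{e(F)/n^2}$.*

*Proof.* For item 1, fix the images of the vertices of $F$ and partition $B$ according to the colors of the images of the edges. The probability that $b$ and $b'$ agree on all these edges is the sum of the squares of the densities of the parts. The new edge splits each part into at most $r$ pieces, so the Cauchy–Schwarz inequality gives the claim.

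For item 2, if $b\neq b'$, then no homomorphism from $K_k$ to $\Gamma_{b,b'}$ is injective.

Item 3 is an inequality of Galvin–Tetali type [GT04], and we follow the Hölder argument of [LZ15]. Fix $\Gamma=\Gamma_{b,b'}|_{X\times X}$ and average over the vertices $v$ on one side of $F$. Each $v$ gives a function of the images of its $d_v$ neighbors. By (2.1) and Jensen's inequality,

$$t(F,\Gamma)\le\prod_v t(K_{d_v,n},\Gamma)^{1/n}\le\prod_v t(K_{n,n},\Gamma)^{d_v/n^2}=t(K_{n,n},\Gamma)^{e(F)/n^2}.$$

Since $e(F)\le n^2$, the claim follows by averaging over $b,b'$ and using concavity. ∎

Items 1 and 2 essentially recover (1.1). To do better, we need edges that cost less than a factor of $r$.

## 3. Substitution and persistence

The objective of this section is the following theorem.

**Theorem 3.1.** *We have $G(r)\le (r/2)^{\binom{r+1}{2}}\,r^{O(r\log r)}$.*

We use a quantitative notion of persistence, whose error term accounts for loops and for the case $b=b'$. In this section, $Z=Z_A$.

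**Definition 3.2.** A graph $F$ on $k$ vertices is *$\alpha$-persistent* if for every graph $H$ and every $v\in V(H)$,

$$Z(H^{v\to F})\ge\alpha\left(Z(H^{v\to\overline K_k})-\frac{2r^4}{N}\right).$$

**Lemma 3.3.** *If $k,k'\ge2$ are even and $k+k'\le r+2$, then $K_{k,k'}$ is $\alpha$-persistent for $\alpha=\frac12(2/r)^{kk'}r^{-k-k'}$.*

*Proof.* Let $H_0=H^{v\to\overline K_{k+k'}}$ and fix $x\in A^{V(H_0)}$. For a pair $e$ of vertices of $H_0$, let $\Gamma_e(b,b')$ be the value of $\Gamma_{b,b'}$ on the image of $e$. The $B\times B$ matrix $\Gamma_e$ is positive semidefinite. So is the matrix with entries $D_e=r\Gamma_e-1$, by the Cauchy–Schwarz inequality.

Entrywise products of positive semidefinite matrices are positive semidefinite, and hence have non-negative averages. Put $\kappa=\prod_{e\in E(H_0)}\Gamma_e$. Expanding the products and averaging over $x,b,b'$, we get

$$r^{kk'}Z(H^{v\to K_{k,k'}})=\mathbb E\,\kappa\prod_{e\in E(K_{k,k'})}(1+D_e)\ \ge\ \mathbb E\,\kappa\prod_{e\in E(K_{k,k'})}(1-D_e). \tag{3.1}$$

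To bound the right-hand side, fix instead $b,b'$ and a homomorphism from $H-v$ to $\Gamma_{b,b'}$. Let $U\subseteq A$ be the set of possible images of $v$. Put $Y=2-r\Gamma_{b,b'}$ and

$$\Sigma(S,T)=\sum_{x\in S^k}\ \sum_{x'\in T^{k'}}\ \prod_{i,i'}Y(x_i,x'_{i'}).$$

Our fixed choice contributes $\Sigma(U,U)/N^{k+k'}$ to the right-hand side of (3.1), and it contributes $(|U|/N)^{k+k'}$ to $Z(H_0)$.

Since $k'$ is even, $\Sigma(S,T)$ is a sum of even powers indexed by $x\in S^k$. Thus it is non-negative and increasing in $S$. By symmetry it is also increasing in $T$. (This parity phenomenon is familiar from graph norms [Hat10].)

Suppose that $b\ne b'$ and $|U|\ge r^4$, and let $I\subseteq U$ be a largest color class of $\chi(\,\cdot\,;b,b')$ in $U$. Then $|I|\ge|U|/r\ge r^3$, and the average of $Y$ on $I\times I$ is $2-r/|I|\ge2-r^{-2}$. Applying Jensen's inequality twice and using $kk'\le r^2$, we get

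$$\Sigma(U,U)\ge\Sigma(I,I)\ge|I|^{k+k'}(2-r^{-2})^{kk'}\ge\tfrac12\,2^{kk'}r^{-k-k'}|U|^{k+k'}.$$

The choices with $b=b'$ or $|U|<r^4$ contribute at most $2r^4/N$ to $Z(H_0)$, and they contribute non-negatively to (3.1). ∎

*Proof of Theorem 3.1.* Let $s\in\{r+1,r+2\}$ be even. Start with $\overline K_s$, viewed as a complete multipartite graph with one part. While some part has size at least $4$, split it into two even parts whose sizes differ by at most $2$, and join them. Each such step is a substitution covered by Lemma 3.3, and each vertex takes part in $O(\log r)$ steps. Finally, add the $s/2$ missing edges to obtain $K_s$.

Let $P$ be $r^{-s/2}$ times the product of the numbers $\alpha/2$ over all splitting steps. Then

$$P\ge(2/r)^{\binom{r+1}{2}}r^{-O(r\log r)}.$$

Suppose $P>4r^4/N$. By induction, the current graph always satisfies $Z\ge P$, so each splitting step multiplies $Z$ by at least $\alpha/2$. With Lemma 2.1(1), this gives $Z(K_s)\ge P>4r^4/N$, contradicting Lemma 2.1(2). Hence $N\le4r^4/P$. ∎

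## 4. Weak randomness in codes

In this section we show that if two words of a code rarely agree on much more than a $\rho/r$ fraction of their positions, then $10\rho$ words rarely disagree pairwise everywhere.

A *code with $J$ blocks of length $M$* is a finite non-empty set $B$ together with a word in $[r]^M$ for each $b\in B$ and $j\in[J]$. Let $k_j(b,b')$ be the fraction of positions at which the $j$th words of $b$ and $b'$ agree. We call $b$ and $b'$ *opposite* if $k_j(b,b')=0$ for all $j$.

Throughout this section, $r$ is sufficiently large, and $J\ge4$, $M\le r^2$ and $\rho\le\sqrt r$ are positive integers. Implicit constants are absolute. We set

$$L=\lceil\ln r\rceil,\qquad W=10\rho,\qquad q=\rho/r,\qquad \sigma=2\rho L^3,\qquad \tau=\sigma^2L^3. \tag{4.1}$$

**Theorem 4.1.** *Suppose that*

$$\mathbb E_{b,b'\in B}\prod_{j=1}^J\left(1+\Big(\frac{k_j(b,b')}{q}\Big)^{\tau}\right)\le2^{J+2}. \tag{4.2}$$

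*Then random elements $b_1,\dots,b_W\in B$ are pairwise opposite with probability less than $r^{-JW}$.*

Encode the $j$th word of $b$ by the unit vector $v_j(b)\in\mathbb R^{[M]\times[r]}$ that equals $M^{-1/2}$ on the graph of the word and $0$ elsewhere. Then $k_j(b,b')=\langle v_j(b),v_j(b')\rangle$. If $\mathbf e$ is the constant positive unit vector, then $\langle v_j(b),\mathbf e\rangle=r^{-1/2}$.

The plan of the proof is as follows. We split $B$ into pieces on which, as far as inner products are concerned, $v_j(b)$ behaves like a fixed vector. By (4.2), these fixed vectors usually have squared length at most $2q$. However, $W$ such vectors cannot be nearly orthogonal while all having a component of order $r^{-1/2}$ along $\mathbf e$.

**Definition 4.2.** A non-empty set $S\subseteq B$ is *weakly random* if there are entrywise non-negative unit vectors $w_j$ and numbers $\lambda_j>0$, for $j\in[J]$, with the following properties.

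1. For all $b\in S$ and $j\in[J]$, we have $\lambda_j\le\langle v_j(b),w_j\rangle\le2\lambda_j$.
2. The *residuals* $y_j(b)=v_j(b)/\langle v_j(b),w_j\rangle-w_j$ satisfy
$$\mathbb E_{b,b'\in S}\prod_j\big(1+\langle y_j(b),y_j(b')\rangle\big)^\sigma\le r^{3J}.$$

Note that $y_j(b)\perp w_j$. Hence, writing $\ell_j(b)=\langle v_j(b),w_j\rangle$, we have

$$1+\langle y_j(b),y_j(b')\rangle=\frac{k_j(b,b')}{\ell_j(b)\,\ell_j(b')}. \tag{4.3}$$

We first show that weakly random subsets always exist.

**Lemma 4.3.** *Every non-empty $S_0\subseteq B$ has a weakly random subset of size at least $r^{-7\sigma^2LJ}|S_0|$.*

*Proof.* Say that a non-empty set $S$ has *level* $\varphi$ if there are non-negative unit vectors $w_j$ such that every $b\in S$ satisfies $\ell_j(b)\ge r^{-2}$ for all $j$ and $\sum_j\ln\ell_j(b)\ge\varphi$. Levels are at most $0$. Taking $w_j=\mathbf e$ shows that $S_0$ has level $-\frac J2\ln r$.

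Suppose that $S$ has level $\varphi\ge-\frac J2\ln r$ and that

$$Q:=\mathbb E_{b,b'\in S}\prod_jk_j(b,b')^\sigma>e^{2\sigma\varphi+J}. \tag{4.4}$$

We claim that some subset of $S$ of relative size at least $r^{-3\sigma J}$ has level $\varphi'=\varphi+J/(4\sigma)$.

Let $F$ consist of $\sigma$ random positions in each block, chosen with repetition. The letters at these positions partition $S$ into at most $r^{\sigma J}$ cells $C$. With $\mu(C)=|C|/|S|$, we have

$$Q=\mathbb E_F\sum_C\mu(C)^2\ge r^{-\sigma J}.$$

Choose $(F,C)$ with probability $\mathbb P(F)\mu(C)^2/Q$, and then choose $b,b'\in C$. The pair $(b,b')$ has density $\prod_jk_j^\sigma/Q$ with respect to the uniform measure on $S^2$. Therefore $Q/\prod_jk_j^\sigma$ has expectation at most $1$, and its conditional expectation given $(F,C)$ is at most $2$ with probability at least $1/2$. Also, $\mu(C)\ge Q/4$ with probability at least $3/4$. Fix a cell $C$ with both properties. By Jensen's inequality,

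$$\mathbb E_{b,b'\in C}\sum_j\ln k_j(b,b')\ge\frac{\ln Q-1}{\sigma}. \tag{4.5}$$

Moreover, $k_j\ge1/M\ge r^{-2}$ on $C\times C$, since the elements of $C$ agree at some position of each block.

We now choose new vectors. Let $w_j$ maximize $\mathbb E_{b\in C}\ln\langle v_j(b),w\rangle$ over the unit vectors $w$ for which all these inner products are positive. The maximum exists because the function tends to $-\infty$ at the boundary of this non-empty set. Let $\ell_j$ refer to the new $w_j$. By Lagrange multipliers,

$$w_j=\mathbb E_{b\in C}\,\frac{v_j(b)}{\ell_j(b)},$$

where the multiplier is seen to be $1$ by taking the inner product with $w_j$. Thus $w_j$ is non-negative, and $\ell_j(b)=\mathbb E_{b'\in C}\,k_j(b,b')/\ell_j(b')\ge r^{-2}$ on $C$. Furthermore,

$$1=\|w_j\|^2=\mathbb E_{b,b'\in C}\frac{k_j(b,b')}{\ell_j(b)\ell_j(b')},$$

so Jensen's inequality gives $2\,\mathbb E\ln\ell_j\ge\mathbb E\ln k_j$.

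By (4.4) and (4.5), the function $\Phi=\sum_j\ln\ell_j$ has mean at least

$$\varphi+\frac{J-1}{2\sigma}\ge\varphi'+\frac{J}{8\sigma}$$

on $C$. Since $\Phi\le0$ and $\varphi'\ge-JL/2$, we have $\Phi\ge\varphi'$ on at least a $1/(4\sigma L)$ fraction of $C$. This set has relative size at least $r^{-\sigma J}/(16\sigma L)\ge r^{-3\sigma J}$ in $S$, which proves the claim.

Starting from $S_0$, the claim can be applied at most $2\sigma L$ times. We reach a set $S$ of size at least $r^{-6\sigma^2LJ}|S_0|$ for which (4.4) fails. By (4.3), the expectation in Definition 4.2(2) is at most $e^J$ for this set.

Each $\ell_j$ takes its values in a union of at most $r$ dyadic intervals. Hence Definition 4.2(1) holds on a subset of $S$ of relative size at least $r^{-J}$. Passing to this subset multiplies the expectation by at most $r^{2J}$. ∎

The next lemma says that residuals are nearly orthogonal to each other and to fixed vectors. Write $\psi(x)=\min\{|x|,1\}$.

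**Lemma 4.4.** *Let $(y_j)$ be the residuals of a random element of a weakly random set. Let $(z_j)$ be either the residuals of an independent random element of a weakly random set, or fixed vectors with $\|z_j\|^2\le1/\sigma$. Then*

$$\mathbb E\,2^{\sigma\sum_j\psi(\langle y_j,z_j\rangle)}\le r^{4J}.$$

*Proof.* Let

$$h(x)=\frac{(1+x)^\sigma+(1-x)^\sigma}{2}=\sum_{i\text{ even}}\binom\sigma ix^i,\qquad \Psi(y)=\bigotimes_j\ \bigoplus_{i\text{ even}}\binom\sigma i^{1/2}y_j^{\otimes i}.$$

Then $\prod_jh(\langle y_j,z_j\rangle)=\langle\Psi(y),\Psi(z)\rangle$, so independence gives

$$\mathbb E\prod_jh(\langle y_j,z_j\rangle)\le\|\mathbb E\Psi(y)\|\,\|\mathbb E\Psi(z)\|.$$

Let $y'$ be an independent copy of $y$. Every mixed moment

$$\mathbb E\prod_j\langle y_j,y'_j\rangle^{i_j}=\Big\|\mathbb E\bigotimes_jy_j^{\otimes i_j}\Big\|^2$$

is non-negative. Expanding Definition 4.2(2) and discarding the terms with some odd $i_j$ therefore gives $\|\mathbb E\Psi(y)\|^2\le r^{3J}$. The same bound holds for $z$, since in the second case $\|\Psi(z)\|^2\le(1+1/\sigma)^{\sigma J}\le e^J$.

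Finally, $\sigma$ is even, so $h(x)\ge\frac12(1+|x|)^\sigma\ge\frac12\,2^{\sigma\psi(x)}$. Thus the expectation in the statement is at most $2^Jr^{3J}$. ∎

*Proof of Theorem 4.1.* By repeated use of Lemma 4.3, partition $B$ into a remainder of density at most $r^{-2JW}$ and weakly random sets of density at least

$$r^{-2JW-7\sigma^2LJ}\ge r^{-8\sigma^2LJ}.$$

Let $S$ be one of these weakly random sets. Call $j$ *heavy* for $S$ if $\lambda_j^2>2q$, and let $\mathcal H$ be the set of heavy indices. Testing against the unit vector $\bigotimes_{j\in\mathcal H}w_j^{\otimes\tau}$, we get

$$\mathbb E_{b,b'\in S}\prod_{j\in\mathcal H}k_j^\tau=\Big\|\mathbb E_{b\in S}\bigotimes_{j\in\mathcal H}v_j(b)^{\otimes\tau}\Big\|^2\ge(2q)^{\tau|\mathcal H|}.$$

By (4.2), it follows that $(|S|/|B|)^2\,2^{\tau|\mathcal H|}\le2^{J+2}$. Hence

$$|\mathcal H|=O(\sigma^2L^2J/\tau)=O(J/L). \tag{4.6}$$

The probability that some $b_i$ lies in the remainder is at most $Wr^{-2JW}$. So it suffices to fix weakly random parts $S_1,\dots,S_W$, not necessarily distinct, and to show that random elements $b_i\in S_i$ are pairwise opposite with probability at most $3r^{-2JW}$.

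Let $w_{ij}$ and $\lambda_{ij}$ be the data of $S_i$, and let $y_{ij}$ be the residuals of $b_i$. Let $\Lambda_j$ be the set of $i$ such that $j$ is not heavy for $S_i$, and put

$$m_j=\sum_{i\in\Lambda_j}\lambda_{ij}w_{ij}.$$

For a set $\mathcal D\subseteq[W]^2\times[J]$, put

$$z_{ij}^{\mathcal D}=\frac1{\sqrt\sigma\,\|m_j\|}\sum_{\substack{i'\in\Lambda_j\\(i,i',j)\notin\mathcal D}}\lambda_{i'j}w_{i'j},$$

with $z^{\mathcal D}_{ij}=0$ if $m_j=0$. Since the $w_{i'j}$ are entrywise non-negative, we have $\|z^{\mathcal D}_{ij}\|^2\le1/\sigma$.

We claim that each of the following statements fails with probability at most $r^{-2JW}$:

$$\sum_j\sum_{i\ne i'}\psi(\langle y_{ij},y_{i'j}\rangle)\le\frac{8JW^2\log_2r}{\sigma}, \tag{4.7}$$

$$\sum_j\sum_i\psi\big(\langle y_{ij},\mathbf e\rangle/\sqrt\sigma\big)\le\frac{6JW\log_2r}{\sigma}, \tag{4.8}$$

$$\sum_j\sum_i\psi(\langle y_{ij},z^{\mathcal D}_{ij}\rangle)\le\frac{7JW\log_2r}{\sigma}\quad\text{for every }\mathcal D\text{ with }|\mathcal D|\le JW. \tag{4.9}$$

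For (4.7), each $b_i$ occurs in $W-1$ unordered pairs. So (2.1) and Lemma 4.4 give

$$\mathbb E\,2^{\frac{\sigma}{W-1}\sum_{i<i'}\sum_j\psi(\langle y_{ij},y_{i'j}\rangle)}\le r^{2JW},$$

and we apply Markov's inequality. For the other two statements, let $T$ be the left-hand side of (4.8), or of (4.9) for a fixed $\mathcal D$. Independence and Lemma 4.4 give $\mathbb E\,2^{\sigma T}\le r^{4JW}$. We apply Markov's inequality again, and for (4.9) we take a union bound over the at most $(eW)^{JW}\le r^{JW}$ choices of $\mathcal D$.

Suppose now, toward a contradiction, that (4.7)–(4.9) hold and that the $b_i$ are pairwise opposite. Let $\mathcal D$ be the set of triples $(i,i',j)$ with $i\ne i'$ and $|\langle y_{ij},y_{i'j}\rangle|>1$. This set is symmetric in $i$ and $i'$. By (4.7), its size is $O(JW/L^2)$, so (4.9) applies to it.

By (4.6)–(4.9) and Markov's inequality over the blocks, there is a single $j$ such that $|\Lambda_j|\ge(1-O(1/L))W$ and the $j$th summand in each of (4.7)–(4.9) is at most $5/J$ times the corresponding right-hand side. Fix this $j$, and drop $j$ and $\mathcal D$ from the notation. Since $WL/\sigma=O(L^{-2})$, the truncation in $\psi$ has no effect on the summands from (4.8) and (4.9). Thus

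$$\sum_{i\ne i'}\psi(\langle y_i,y_{i'}\rangle)=O\Big(\frac{W^2L}{\sigma}\Big),\qquad\sum_i|\langle y_i,\mathbf e\rangle|=O\Big(\frac{WL}{\sqrt\sigma}\Big),\qquad\sum_i|\langle y_i,z_i\rangle|=O\Big(\frac{WL}{\sigma}\Big).$$

We estimate $\|m\|$ in two ways, using that $\lambda_i\le\sqrt{2q}$ for $i\in\Lambda$ and that $q/\sigma=1/(2rL^3)$.

First, Definition 4.2(1) gives $\lambda_i\langle w_i+y_i,\mathbf e\rangle\ge1/(2\sqrt r)$. Hence

$$\|m\|\ge\langle m,\mathbf e\rangle\ge\frac{|\Lambda|}{2\sqrt r}-\sqrt{2q}\sum_i|\langle y_i,\mathbf e\rangle|\ge\Big(\frac12-o(1)\Big)\frac W{\sqrt r}. \tag{4.10}$$

Second, for $i\ne i'$ the vectors $w_i+y_i$ and $w_{i'}+y_{i'}$ are orthogonal, so

$$\langle w_i,w_{i'}\rangle=-\langle y_i,w_{i'}\rangle-\langle w_i,y_{i'}\rangle-\langle y_i,y_{i'}\rangle.$$

We use this identity for the pairs outside $\mathcal D$. For the pairs in $\mathcal D$ we use $\langle w_i,w_{i'}\rangle\le1=\psi(\langle y_i,y_{i'}\rangle)$ instead. Multiply by $\lambda_i\lambda_{i'}$, sum over distinct $i,i'\in\Lambda$, and add the diagonal terms. Since $y_i\perp w_i$, we get

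$$\begin{aligned}\|m\|^2&\le2qW+2\sqrt{2q\sigma}\,\|m\|\sum_i|\langle y_i,z_i\rangle|+2q\sum_{i\ne i'}\psi(\langle y_i,y_{i'}\rangle)\\&\le\frac{W^2}{5r}+O\Big(\frac{W\|m\|}{\sqrt{rL}}\Big)+O\Big(\frac{W^2}{rL^2}\Big).\end{aligned}$$

Therefore $\|m\|\le(1/\sqrt5+o(1))W/\sqrt r$, which contradicts (4.10) for large $r$. ∎

## 5. Weak randomness in grids

In this section we return to the coloring fixed in Section 2.2 and prove our main theorem.

**Theorem 5.1.** *For all sufficiently large $r$, we have $G(r)\le\big(2\,r^{13/28}\ln r\big)^{r^2}$.*

Let $\rho=\lfloor r^{1/7}/L^4\rfloor$, with $L,W,q,\sigma,\tau$ as in (4.1), and put

$$n=\Big\lceil\frac{r+1}2\Big\rceil,\qquad u=\Big\lceil\sqrt{2\tau/q}\Big\rceil,\qquad g=2uW,\qquad p=gu.$$

Then $\tau=4\rho^2L^9$ and $u\le3\sqrt{\rho r}\,L^{9/2}$. For large $r$, it follows that

$$g\tau\le240\,\rho^{7/2}\sqrt r\,L^{27/2}\le\frac{240\,r}{\sqrt L}\le n,\qquad u\le r,\qquad p\le r^2. \tag{5.1}$$

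We may assume that $N\ge r^r$.

For $x\in A^{2p}$, let $\pi(x)$ be the probability that random columns $b_1,\dots,b_W$ are distinct and that each map $\chi(\,\cdot\,;b_i,b_{i'})$ with $i\ne i'$ is constant on the entries of $x$. Call $x$ *good* if its entries are distinct and $\pi(x)\ge r^{-2pW^2}$.

**Lemma 5.2.** *There is $X\subseteq A$ with $|X|\ge Nr^{-W^2/2}$ such that at least half of the tuples in $X^{2p}$ are good.*

*Proof.* Choose a random tuple of $W$ distinct columns. The maps $\chi(\,\cdot\,;b_i,b_{i'})$ partition $A$ into at most $r^{W^2/2}$ classes. Let $X$ be a largest class, and choose $x\in X^{2p}$.

Since $W$ independent columns are distinct with probability at least $1/2$, each fixed $x\in A^{2p}$ is chosen with probability at most $2\pi(x)r^{pW^2}N^{-2p}$. Hence $\pi(x)<r^{-2pW^2}$ with probability at most $2r^{-pW^2}$. Also, $x$ has a repeated entry with probability at most $2p^2r^{W^2/2}/N$. Both quantities are $o(1)$, so some choice of columns gives the required $X$. ∎

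**Proposition 5.3.** *The set $X$ of Lemma 5.2 satisfies $Z_X(K_{n,n})>(q/2)^{n^2}$.*

*Proof.* Suppose not. Write a tuple in $X^{2p}$ as $x=(a_{\alpha,i},a'_{\alpha,i})_{\alpha\in[g],\,i\in[u]}$. It defines a code on $B$ with $J=g^2$ blocks of length $M=u^2\le r^2$, in which the word of $b$ in block $j=(\alpha,\beta)$ is

$$\big(\chi(a_{\alpha,i},a'_{\beta,i'};b)\big)_{i,i'\in[u]}.$$

Fix a set $\mathcal J$ of blocks, and choose $\tau$ random positions, with repetition, in each of them. After merging repetitions, these positions are the edges of a random bipartite graph $F$ on the $2p$ indices of $x$. We have

$$\mathbb E_x\,\mathbb E_{b,b'}\prod_{j\in\mathcal J}k_j(b,b')^\tau=\mathbb E_F\,Z_X(F).$$

Each index occurs in $g$ blocks. By (5.1), the graph $F$ has maximum degree at most $g\tau\le n$ and at most $g^2\tau\le n^2$ edges. Lemma 2.1(3) therefore gives $Z_X(F)\le(q/2)^{e(F)}$.

Expose the positions one at a time. Each repeats an earlier one with conditional probability at most $\tau/u^2\le q/2$, and otherwise it adds an edge. Thus

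$$\mathbb E_F\,(q/2)^{e(F)}\le q^{\tau|\mathcal J|}.$$

Summing over $\mathcal J$, the left-hand side of (4.2) has expectation at most $2^J$ over $x$. So (4.2) holds for at least $3/4$ of the tuples in $X^{2p}$, and in particular for some good $x$.

Fix this $x$, and let $b_1,\dots,b_W$ be columns counted by $\pi(x)$. For $i\ne i'$, the entries of $x$ are distinct and lie in one color class of a proper coloring of $\Gamma_{b_i,b_{i'}}$. Hence $b_i$ and $b_{i'}$ are opposite. So $W$ random columns are pairwise opposite with probability at least $r^{-2pW^2}=r^{-JW}$, contradicting Theorem 4.1. ∎

*Proof of Theorem 5.1.* The clique $K_{2n}$ is obtained by substituting $K_n$ for both ends of an edge. It is thus $K_{n,n}$ with $n(n-1)$ further edges. Proposition 5.3 and Lemma 2.1(1) give

$$Z_X(K_{2n})\ge(q/2)^{n^2}r^{-n(n-1)}=(\rho/2)^{n^2}r^{-\binom{2n}2}.$$

On the other hand, $2n\ge r+1$, so Lemmas 2.1(2) and 5.2 give

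$$Z_X(K_{2n})\le\frac{3n^2r^{W^2/2}}{N}\le\frac{r^r}{N}.$$

Since $r+1\le2n\le r+2$ and $\rho/2\ge r^{1/7}/(4L^4)$, we conclude that

$$N\le r^{r^2/2+O(r)}\left(\frac{4L^4}{r^{1/7}}\right)^{r^2/4}=\big((\sqrt2+o(1))\,r^{13/28}\ln r\big)^{r^2}.$$

Applying this with $N=G(r)-1$ proves the theorem. ∎

The connection between grids and triple systems described in [CFLS15] gives the following consequence.

**Corollary 5.4.** *If $r$ is sufficiently large, then every $r$-coloring of the triples of a set of size at least $2\big(2\,r^{13/28}\ln r\big)^{r^2}$ has four points whose triples use at most two colors.*

*Proof.* Take disjoint sets $A$ and $B$ of size $G(r)$. Let $\chi(a,a';b)$ be the color of $\{a,a',b\}$, and let $\chi(a;b,b')$ be the color of $\{a,b,b'\}$. An alternating rectangle gives the four points. ∎

## 6. Conclusion and open problems

We showed that the exponent in the two-dimensional cube lemma can be lowered from $r^2/2$ to $(13/28+o(1))r^2$. The constant comes from the degree constraint (5.1), and we have no reason to think that it is optimal. The gap to the lower bound of [CFLS15] remains very large.

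The two gains that we obtained behave differently under substitution. The factor $2$ of Lemma 3.3 is persistent, so it applies to almost all edges of a clique. We proved the gain $r^{1/7-o(1)}$ only for one complete bipartite graph, so it applies to half of the edges. Is a polynomial gain also persistent? More ambitiously, is $G(r)=r^{o(r^2)}$?

Both of our proofs end by finding a clique on at least $r+1$ vertices in an agreement graph, although chromatic number greater than $r$ would suffice. It would be interesting to use this freedom to prove $G(r)\le2^{r^{2-c}}$ for some $c>0$, or even a quasi-polynomial bound. Finally, we have not treated the cube lemma in higher dimensions, which is the case relevant to the Hales–Jewett numbers.
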